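\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[french,english]{babel}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{Theo}{Theorem}[subsection]
\newtheorem{Prop}[Theo]{Proposition}
\newtheorem{Lem}[Theo]{Lemma}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Def}[Theo]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Pre}{\mathcal P^{\mathrm{re}}}
\newcommand{\Sch}{\mathcal S}
\newcommand{\Orb}{\operatorname{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\mgot}{\mathfrak m}
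\newcommand{\ngot}{\mathfrak n}
\newcommand{\pid}{\mathfrak p}
\title{Zeta values of number fields of arbitrary degree as Fourier coefficients of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\selectlanguage{french}
\begin{abstract}
Nous montrons que les valeurs en un entier négatif impair des fonctions zêta des anneaux $\Z[x]/(f)$, où $f$ parcourt les polynômes unitaires de degré $n$ à racines réelles, s'assemblent en une forme modulaire holomorphe. Cela étend à tout degré le théorème de Cohen sur les corps quadratiques réels et fournit une formule de Poisson pour la transformation de Dunkl.
\end{abstract}
\selectlanguage{english}
\begin{abstract}
We show that the values at a negative odd integer of the zeta functions of the rings $\Z[x]/(f)$, where $f$ runs through the monic polynomials of degree $n$ with real roots, assemble into a holomorphic modular form. This extends Cohen's theorem on real quadratic fields to every degree and yields a Poisson summation formula for the Dunkl transform.
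\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}
\subsection{Class number relations and zeta values}
This manuscript is concerned with the relations between the zeta values of different number fields of the same degree.

In degree 2, such relations are classical. They begin with the class number relations of Kronecker and Hurwitz, and they are explained by the theorems of D.~Zagier \cite{ZagierClasses} and H.~Cohen \cite{Cohen}. For $k\geq2$ even, Cohen proved that the numbers $\zeta_F(1-k)$, as $F$ varies among real quadratic fields, are Fourier coefficients of a single modular form of weight $k+1/2$. In degree 3, the zeta values of totally real fields are Fourier coefficients of an Eisenstein series on the exceptional group $G_2$ (\cite{JiangRallis,GGS,Xiong}).

Both results come from a parametrization of rings by the characters of a unipotent radical, and nothing of the sort is available in general degree. A theorem of Siegel does realize $\zeta_F(1-k)$ as the constant term of a modular form for every totally real $F$, but this form depends on $F$ and relates no two fields to each other. The question thus arises whether the modularity of zeta values is an accident of low degree. We prove that it holds in all degrees.

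For a monic polynomial $f\in\Z[x]$ with complex roots $\alpha_1,\dots,\alpha_n$, put
\[
R_f=\Z[x]/(f),\qquad\zeta(f,s)=\sum_{I\subset R_f}[R_f:I]^{-s},\qquad Q(f)=\alpha_1^2+\dots+\alpha_n^2\in\Z,
\]
the sum being over the ideals of finite index. If $R_f$ is the ring of integers of a field $F$, then $\zeta(f,s)=\zeta_F(s)$. We allow $f$ to be reducible and to have multiple roots. In all cases $\zeta(f,s)$ has a meromorphic continuation with no pole other than $s=1$. Let $\Pre(\Z)$ be the set of those $f$ of degree $n$ whose roots are all real. Only finitely many of them have a given value of $Q$.

Here is the simplest case of our results. Theorem \ref{TheoMain} also allows Dirichlet characters, congruence conditions on $f$ and polynomial weights.

\begin{Theo}\label{TheoIntro}
Let $n\geq2$ and let $k\geq2$ be even. Put
\[
\kappa=\frac n2+\frac{kn(n-1)}2,\qquad c_{n,k}=\zeta(1-k)\zeta(1-2k)\cdots\zeta(1-nk).
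\]
\begin{enumerate}[(i)]
\item The series
\[
H_{n,k}(\tau)=\sum_{f\in\Pre(\Z)}\zeta(f,1-k)\,q^{Q(f)}
\]
is a holomorphic modular form of weight $\kappa$ on $\Gamma_0(4)$ with constant term $c_{n,k}$.
\item Suppose that $8$ divides $kn(n-1)$, and let $r_{2\kappa}(l)$ be the number of representations of $l$ as a sum of $2\kappa$ squares. Then
\[
\sum_{f\in\Pre(\Z),\ Q(f)=l}\zeta(f,1-k)=c_{n,k}\,r_{2\kappa}(l)+O(l^{\kappa/2}).
\]
\item Let $\mathcal F_k$ be the Dunkl transform on $\R^n$ attached to the symmetric group and the multiplicity $k$. For every symmetric Schwartz function $u$ on $\R^n$,
\[
\sum_{f\in\Pre(\Z)}\zeta(f,1-k)\,(\mathcal F_ku)(\alpha_1,\dots,\alpha_n)
=(-1)^{kn(n-1)/4}\sum_{f\in\Pre(\Z)}\zeta(f,1-k)\,u(\alpha_1,\dots,\alpha_n).
\]
\end{enumerate}
\end{Theo}

For $n=2$, assertion (i) amounts to class number relations of Cohen, and his series of weight $k+1/2$ is obtained by fixing the trace of $f$ (corollary \ref{CorTrace}). For $n\geq4$ we know of no earlier statement of the theorem, even as a conjecture. The related literature is discussed in subsection \ref{SubKnown}.

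Spaces of modular forms being finite-dimensional, the theorem gives infinitely many linear relations between zeta values in each degree. We write them down for $k=2$ and $n=3,4$ in subsection \ref{SubExamples}. Assertion (iii) is an analogue of Poisson's formula in which $\Z^n$ is replaced by the Galois-stable $n$-tuples of totally real algebraic integers.

\subsection{Outline of the proof}
\subsubsection{Cyclic pairs and theta integrals}
The ideals of all the rings $R_f$ are parametrized at once by the $\GL_n(\Z)$-orbits of pairs $(A,v)$, where $A$ is an integral matrix and $v$ is an integral cyclic vector for $A$. Under this parametrization, $Q(f)$ becomes the quadratic form $\tr A^2$. Formally, the series $\sum_f\zeta(f,s)u(f)$ is therefore the integral over $\SL_n(\R)/\SL_n(\Z)$ of a theta series in $A$ against an Eisenstein series in $v$. This is a Lie algebra version of the integral of H.~Jacquet and D.~Zagier \cite{JacquetZagier}.

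For a general test function the integral diverges. Following the method of S.~Kudla and S.~Rallis \cite{KudlaRallis}, we regularize it with a central element of the enveloping algebra. The outcome is a tempered distribution $J$ which is automorphic for the Weil representation.

\subsubsection{Trivial zeros and the Calogero--Moser operator}
Two difficulties remain. The form $\tr A^2$ is indefinite, so that its theta series are not holomorphic. Moreover, $J$ receives contributions from the non-cyclic pairs, and we do not compute them.

We use only test functions supported on cyclic pairs. They are not stable under the Weil representation, but they are stable under its Lie algebra and under the Borel subgroup $B$. On their orbital integrals, the infinitesimal rotation acts as the Calogero--Moser oscillator, of which $e^{-2\pi Q(f)}$ is an eigenfunction. This eigenfunction grows exponentially in the directions where the roots leave the real line, so it has to be cut off there. At $s=1-k$ the cut-off is harmless, because $\zeta(f,s)$ has a trivial zero as soon as $f$ has a non-real root. The automorphic form attached to our test function thus satisfies the differential equation of weight $\kappa$ at the points of $B$. The translates of $B$ by a congruence subgroup are dense, so the equation holds everywhere.

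\subsubsection{Organization of the manuscript}
Section \ref{SecZeta} treats the zeta functions of the rings $R_f$ and reviews earlier work. Section \ref{SecTheta} constructs $J$. Section \ref{SecMain} contains the general theorem, its corollaries, numerical examples and the proof. The facts we use about the Dunkl transform are gathered in an appendix.

\subsubsection*{Notations}
Throughout, $n\geq2$ and $r=n(n-1)/2$. We write $\Pol$ for the affine space of monic polynomials of degree $n$, with the coefficients as coordinates, and $\Pre\subset\Pol(\R)$ for the set of polynomials whose roots are all real. Symmetric polynomials in $\alpha_1,\dots,\alpha_n$ are viewed as functions on $\Pol$. The polynomial with roots $t\alpha_i$ is written $f_t$, and the one with roots $\alpha_i+\frac12$ is written $f^+$. The characteristic polynomial of a matrix $A$ is $f_A$, and $Q(A)=\tr A^2=Q(f_A)$. For $s\in\C$, put
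\[
\Delta_s=\sum_i\frac{\partial^2}{\partial\alpha_i^2}+2s\sum_{i<j}\frac1{\alpha_i-\alpha_j}\Big(\frac\partial{\partial\alpha_i}-\frac\partial{\partial\alpha_j}\Big).
\]

We write $e(x)=e^{2\pi ix}$, $q=e(\tau)$ and $\theta(\tau)=\sum_{l\in\Z}q^{l^2}$. Square roots are principal. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in $\Gamma_0(4)$, put $j(\gamma,\tau)=\theta(\gamma\tau)/\theta(\tau)=\nu(\gamma)\sqrt{c\tau+d}$. A form of weight $\kappa$ on $\Gamma_0(4)$ transforms by $j^{2\kappa}$.

Dirichlet characters modulo $N$ need not be primitive. They vanish at the integers not prime to $N$, and the character modulo $1$ is identically $1$. The letter $\mathbf p$ stands for a continuous seminorm on a Schwartz space, which may change from line to line.

\section{Zeta functions of monogenic rings}\label{SecZeta}
\subsection{Cyclic pairs}
The group $\GL_n$ acts on the pairs formed by an $n\times n$ matrix and a column vector by $g(A,v)=(gAg^{-1},gv)$. Put
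\[
K(A,v)=(v\,|\,Av\,|\cdots|\,A^{n-1}v),\qquad D(A,v)=\det K(A,v).
\]
A pair is \emph{cyclic} if $D(A,v)\neq0$. Let $x_f$ be the pair formed by the companion matrix of $f$ and the first basis vector, so that $K(x_f)=1$. Then
\begin{equation}\label{EqChart}
\GL_n\times\Pol\longrightarrow\{D\neq0\},\qquad(g,f)\longmapsto gx_f
\end{equation}
is an isomorphism of varieties over $\Q$, with inverse $(A,v)\mapsto(K(A,v),f_A)$.

\begin{Lem}\label{LemOrbits}
Let $f\in\Pol(\Z)$ and $l\geq1$. The group $\SL_n(\Z)$ acts freely on the integral pairs with $f_A=f$ and $D(A,v)=l$. The orbits are in bijection with the ideals of index $l$ of $R_f$.
\end{Lem}
\begin{proof}
The action is free by \eqref{EqChart}. Such a pair makes $\Z^n$ an $R_f$-module containing $R_fv\simeq R_f$ with index $l$. The orbits therefore correspond to the $R_f$-modules $\Lambda\subset R_f\otimes\Q$ containing $R_f$ with index $l$. The coefficient of $x^{n-1}$ in a product defines a perfect pairing on $R_f$, and passing to the dual lattice exchanges these $\Lambda$ with the ideals of index $l$.
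\end{proof}

\subsection{Euler factors and trivial zeros}
Let $\chi$ be a Dirichlet character modulo $N$. For $f\in\Pol(\Z)$ and a number field $F$, put
\[
L(f,\chi,s)=\sum_{I\subset R_f}\frac{\chi([R_f:I])}{[R_f:I]^s},\qquad
L(F,\chi,s)=\sum_{\mathfrak a\subset\mathcal O_F}\frac{\chi(\mathbf N\mathfrak a)}{\mathbf N\mathfrak a^s}.
\]
Comparison with the zeta function of $\Z^n$ shows that the first series converges absolutely for $\Re s>n$.

The next proposition is in \cite{Yun} when $f$ is separable, and its generic Euler factors were found by T.~Rossmann \cite{Rossmann}. We give a proof because we need to know that the remaining factors bring no pole.

\begin{Prop}\label{PropEuler}
Write $f=\prod_if_i^{m_i}$, with distinct monic irreducible $f_i$, and put $F_i=\Q[x]/(f_i)$. There are polynomials $E_p\in1+t\Z[t]$, equal to $1$ when $p$ does not divide the discriminant of $\prod_if_i$, such that
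\[
L(f,\chi,s)=\prod_pE_p(\chi(p)p^{-s})\ \prod_i\prod_{j=1}^{m_i}L(F_i,\chi^j,js-j+1).
\]
\end{Prop}
\begin{proof}
Fix $p$, and put $R=R_f\otimes\Z_p$ and $W=R[1/p]$. By the duality in the proof of lemma \ref{LemOrbits}, the Euler factor at $p$ is $Z(\chi(p)p^{-s})$, where
\[
Z(p^{-s})=\sum_{\Lambda\supset R}[\Lambda:R]^{-s}=\int_{\GL(W)}\phi(gxg^{-1},g1)\,|\det g|^s\,dg.
\]
Here $\Lambda=g^{-1}R$ is stable under $x$, $\phi$ is the characteristic function of $\End_{\Z_p}(R)\times R$, and $\GL_{\Z_p}(R)$ has volume $1$.

Let $x=S+X$ be the Jordan decomposition. The algebra $E=\Q_p[S]$ is the product of the completions $E_\pid$ of the $F_i$ above $p$, and $W=\prod_\pid E_\pid[X]/(X^{m_\pid})$, where $m_\pid=m_i$ if $\pid$ is a prime of $F_i$. Choose $c$ such that $p^c\mathcal O_E\subset R$. Every lattice $\Lambda$ stable under $x$ satisfies $\Lambda\subset\mathcal O_E\Lambda\subset p^{-c}\Lambda$. As $\GL_E(W)$ is transitive on $\mathcal O_E$-lattices, these $\Lambda$ lie in finitely many $\GL_E(W)$-orbits. Hence $Z(p^{-s})$ is a finite $\C[p^{\pm s}]$-linear combination of products over $\pid$ of integrals
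\[
\int_{\GL_m(E_\pid)}\phi'(gXg^{-1},ge_m)\,|\det g|_\pid^s\,dg\qquad(m=m_\pid).
\]
In this integral $\phi'$ is a Schwartz--Bruhat function, $X$ is the upper triangular Jordan block and $e_m$ is the last basis vector.

Average $\phi'$ over $\GL_m(\mathcal O_\pid)$ and use the Iwasawa decomposition. The integral becomes one over the upper triangular group, with its right Haar measure $d_rb$. Let $\ngot$ be the space of strictly upper triangular matrices. On $\ngot\times E_\pid^m$, denote by $y_1,\dots,y_{m-1}$ the superdiagonal entries of the matrix and by $y_m$ the last coordinate of the vector. The map $b\mapsto(bXb^{-1},be_m)$ is a bijection onto the set $y_1\cdots y_m\neq0$. Under this map $\det b=\prod_jy_j^j$, and an additive Haar measure corresponds to $|\det b|_\pid d_rb$. Up to a constant, the integral is thus
\[
\int_{\ngot\times E_\pid^m}\phi'\cdot\prod_{j=1}^m|y_j|_\pid^{j(s-1)}\ \in\ \C[p^{\pm s}]\cdot\prod_{j=1}^m\big(1-\mathbf N\pid^{\,j-1-js}\big)^{-1}.
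\]
It follows that $E_p(t)=Z(t)\prod_{\pid,j}(1-\mathbf N\pid^{\,j-1}t^{j\deg\pid})$ is a Laurent polynomial. It also lies in $1+t\Z[[t]]$.

If $p$ does not divide the discriminant of $\prod_if_i$, Hensel's lemma gives $R=\prod_\pid\mathcal O_\pid[X]/(X^{m_\pid})$. There is then a single orbit and each $\phi'$ is the characteristic function of the integral points. So $E_p$ is constant, hence equal to $1$.
\end{proof}

\begin{Cor}\label{CorZero}
The function $L(f,\chi,s)$ is meromorphic on $\C$ and holomorphic outside $s=1$. Let $k\geq1$ satisfy $\chi(-1)=(-1)^k$. If $f\notin\Pre$, then $L(f,\chi,1-k)=0$.
\end{Cor}
\begin{proof}
The first assertion follows from proposition \ref{PropEuler}. If $f\notin\Pre$, some $F_i$ has a complex place. The functional equation of Hecke $L$-functions then gives $L(F_i,\chi,1-k)=0$, except perhaps when $k=1$ and the Hecke character $\chi\circ\mathbf N$ is trivial. In that case $N>1$, because $\chi$ is odd. So $L(F_i,\chi,s)=\zeta_{F_i}(s)\prod_{\pid|N}(1-\mathbf N\pid^{-s})$ vanishes at $s=0$ as well.
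\end{proof}

\subsection{Review of earlier work}\label{SubKnown}
If $f$ is quadratic of discriminant $d\geq0$ and $k$ is even, then $\zeta(f,1-k)=\zeta(1-k)H(k,d)$, where the $H(k,d)$ are the coefficients of the series of \cite{Cohen} (see also \cite{ZagierZeta}). R.-H.~Su \cite{Su} extended Cohen's construction to quadratic extensions of totally real fields. For $n=3$, A.~Pollack \cite{Pollack} obtains holomorphic forms of half-integral weight from the Fourier--Jacobi coefficients of modular forms on exceptional groups. One may expect the cubic case of our theorem to follow from this and \cite{GGS,Xiong}, and we claim no novelty for that case.

For $k=\frac12,1,2$, the transform $\mathcal F_k$ is the Fourier transform of invariant functions on real, complex or quaternionic hermitian matrices. Lattices of such matrices therefore give summation formulas and theta series in every degree, which the mass formula relates to class numbers of CM fields when $k=1$ and to the numbers $\zeta_F(-1)$ when $k=2$. For $n\geq4$, other values of $k$ have no such matrix model.

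W.~Zhang \cite{Zhang} combines the Weil representation with orbital integrals of a matrix, a vector and a covector. There the polynomial $f$ is fixed and the Weil representation acts on the vectors, whereas here it acts on the matrix and mixes the polynomials. Our series are also close in spirit to the generating series of special cycles of \cite{KudlaMillson,FunkeMillson,Branchereau}. The proof uses none of these results.

\section{The regularized theta integral}\label{SecTheta}
\subsection{Orbital integrals}
Let $G$ be the identity component of $\GL_n(\R)$. We write $g=th$, with $t>0$ and $h\in\SL_n(\R)$, and use the Haar measure $dg=dh\,dt/t$. Let $\Sch$ be the Schwartz space of $M_n(\R)\times\R^n$.

\begin{Def}
The space $\Sch^\circ$ consists of the $\varphi\in\Sch$ whose support is mapped by $K$ into a compact subset of $G$. For $\varphi\in\Sch^\circ$ and $f\in\Pol(\R)$, put
\[
\Orb_s\varphi(f)=\int_G\varphi(gx_f)(\det g)^s\,dg.
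\]
\end{Def}
This integral is entire in $s$ and smooth in $f$. The space $\Sch^\circ$ is stable under all differential operators with polynomial coefficients.

\begin{Lem}\label{LemOrb}
Fix $s\in\C$.
\begin{enumerate}[(i)]
\item There is a continuous linear map $u\mapsto\varphi_u$ from the Schwartz space of $\Pol(\R)$ to $\Sch$ such that $\varphi_u\in\Sch^\circ$ and $\Orb_s\varphi_u=u$.
\item Let $\varphi\in\Sch^\circ$ and $t>0$. The functions $\varphi(tA,v)$, $\varphi(A,tv)$ and $\varphi(A+\frac12,v)$ belong to $\Sch^\circ$. Their orbital integrals at $f$ are respectively
\[
t^{-rs}\Orb_s\varphi(f_t),\qquad t^{-ns}\Orb_s\varphi(f),\qquad\Orb_s\varphi(f^+).
\]
\end{enumerate}
\end{Lem}
\begin{proof}
Choose $\beta\in C_c^\infty(G)$ with $\int\beta(g)(\det g)^sdg=1$ and put $\varphi_u(A,v)=u(f_A)\beta(K(A,v))$. On the support of this function, $|(A,v)|\ll1+|f_A|$ by \eqref{EqChart}. This gives (i). The three substitutions in (ii) multiply $K(A,v)$ on the right by $\diag(1,t,\dots,t^{n-1})$, by $t$ and by a fixed unipotent matrix respectively. The formulas follow by a change of variable.
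\end{proof}

Let $\square=\sum_{i,j}\partial^2/\partial A_{ij}\partial A_{ji}$ be the Laplacian of $Q$. The following computation is a form of the radial part construction of P.~Etingof and V.~Ginzburg (\cite{EtingofGinzburg,GanGinzburg}).

\begin{Prop}\label{PropRadial}
The operator $\Delta_s$ is a differential operator on $\Pol$ with polynomial coefficients. For all $\varphi\in\Sch^\circ$,
\[
\Orb_s(\square\varphi)=\Delta_{1-s}\Orb_s\varphi.
\]
\end{Prop}
\begin{proof}
Pull back $dA\,dv$ by \eqref{EqChart}. By equivariance, the result is $\det g\;dg\,df$ times a polynomial in $f$. This polynomial has no complex zero, so it is a constant. Hence there is $c>0$ such that
\begin{equation}\label{EqPush}
\int_{\Pol(\R)}\Orb_s\varphi(f)u(f)\,df=c\int_{D>0}\varphi(A,v)u(f_A)D(A,v)^{s-1}dA\,dv
\end{equation}
for all $u\in C_c^\infty(\Pol(\R))$.

The map $u\mapsto D^{1-s}\square(D^{s-1}u(f_A))$ is a differential operator in $u$ whose coefficients are $\GL_n$-invariant regular functions on $\{D\neq0\}$. By \eqref{EqChart}, they are polynomials on $\Pol$. The coefficient of order zero is homogeneous of degree $-2$ in $A$, so it vanishes.

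We compute the rest at $A=\diag(\alpha_1,\dots,\alpha_n)$ with $\alpha_1>\dots>\alpha_n$. By Harish-Chandra's formula, $\square(u(f_A))=\Delta_1u$. The gradient of $u(f_A)$ is diagonal, and on diagonal matrices $D=\pm\delta\,v_1\cdots v_n$, where $\delta=\prod_{i<j}(\alpha_i-\alpha_j)$. The cross term is therefore $2(s-1)\sum_i(\partial_i\log\delta)\partial_iu$. Altogether,
\[
\square(D^{s-1}u)=D^{s-1}\Delta_su.
\]

Integrating by parts in \eqref{EqPush}, we are reduced to showing that $\Delta_{1-s}$ is the transpose of $\Delta_s$ for the measure $df$. Both have polynomial coefficients, so we may check this on the chamber $\alpha_1>\dots>\alpha_n$. There $df=\delta\,d\alpha$ and
\[
\Delta_s=\delta^{-s}\Big(\sum_i\partial_i^2-2s(s-1)\sum_{i<j}(\alpha_i-\alpha_j)^{-2}\Big)\delta^s.
\]
The operator in parentheses is symmetric for $d\alpha$ and is unchanged by $s\mapsto1-s$. The claim follows.
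\end{proof}

\subsection{The Weil representation}
Let $\Mp$ be the group of pairs $(\gamma,\xi)$, where $\gamma\in\SL_2(\R)$ and $\xi$ is a holomorphic square root of $c\tau+d$. For $\tau=x+iy$, put
\[
b_\tau=\left(\begin{pmatrix}y^{1/2}&xy^{-1/2}\\0&y^{-1/2}\end{pmatrix},y^{-1/4}\right),\qquad
\sigma=\left(\begin{pmatrix}0&-1/2\\2&0\end{pmatrix},\sqrt{2\tau}\right).
\]
The elements $b_\tau$ form a subgroup $B$ of $\Mp$.

The form $Q$ has signature $(n+r,r)$. Its Weil representation $\omega$ is a smooth representation of $\Mp$ on the Schwartz space of $M_n(\R)$ which commutes with conjugation by $\SL_n(\R)$. It satisfies (\cite[\S1]{Shintani})
\begin{equation}\label{EqWeil}
\omega(b_\tau)\psi(A)=y^{n^2/4}e(xQ(A))\psi(\sqrt yA),\qquad
\omega(\sigma)\psi(A)=e(-n/8)\int\psi(A')e(-\tr AA')\,dA'.
\end{equation}
The element $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ of the Lie algebra acts by $i\mathcal H$, where
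\[
\mathcal H=2\pi Q-\square/8\pi.
\]
We let $\omega$ act on $\Sch$ through the variable $A$. The subspace $\Sch^\circ$ is stable under $\mathcal H$ and under $\omega(B)$.

We need the transformation law of theta series. Let $\mathbf a:M_n(\Z)\to\C$ be periodic modulo $M$, let $\gamma\in\Gamma_0(4M^2)$ and let $\tilde\gamma=(\gamma,\sqrt{c\tau+d})$. Then
\begin{equation}\label{EqTheta}
\sum_{A\in M_n(\Z)}\mathbf a(A)\,\omega(\tilde\gamma)\psi(A)=\nu(\gamma)^n\sum_{A\in M_n(\Z)}\mathbf a(dA)\,\psi(A).
\end{equation}
Indeed, $(M_n(\Z),Q)$ is the orthogonal sum of $n$ copies of $(\Z,x^2)$ and $r$ copies of $(\Z^2,2xy)$. For the first lattice, the formula with multiplier $\nu(\gamma)$ is classical (\cite[Proposition 2.1]{Shimura}, \cite[\S1]{Shintani}). For the second, the Fourier transform in $y$ turns the Weil representation into the linear action of $\SL_2(\R)$ on the plane, and Poisson summation in $y$ gives the formula with multiplier $1$.

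\begin{Lem}\label{LemDense}
If $\tilde\Gamma\subset\Mp$ is the inverse image of a subgroup $\Gamma$ of finite index in $\SL_2(\Z)$, then $\tilde\Gamma B$ is dense in $\Mp$.
\end{Lem}
\begin{proof}
The image of $B$ in $\SL_2(\R)$ is the stabilizer of the ray through $(1,0)$. We must show that the $\Gamma$-orbit of this ray is dense in the circle of rays. Any rational line not containing $(1,0)$ is fixed by a non-trivial unipotent element of $\Gamma$. The positive and negative powers of this element move our ray towards the two rays of that line.
\end{proof}

\subsection{Regularization}
\subsubsection{A central element of the enveloping algebra}
Let $\rho_1$ and $\rho_2$ be the actions of $\SL_n(\R)$ on functions of $A$ and of $v$ given by $\rho_1(h)\psi(A)=\psi(h^{-1}Ah)$ and $\rho_2(h)\phi(v)=\phi(h^{-1}v)$. We use the same letters for the actions of the enveloping algebra $\mathcal U$ of $\mathfrak{sl}_n$.

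For $1\leq a<n$, let $\mgot_a\oplus\ngot_a\subset M_n(\R)$ be the algebra of block upper triangular matrices of type $(a,n-a)$, with $\mgot_a$ block diagonal. Put $Z_a=\diag(n-a,\dots,n-a,-a,\dots,-a)$, a central element of $\mgot_a$ of trace zero.

\begin{Lem}\label{LemCentral}
There exist a central element $z$ of $\mathcal U$ and a non-zero polynomial $z(s)$ with the following properties.
\begin{enumerate}[(i)]
\item For all $a$, all $Y\in\mgot_a$ and all Schwartz functions $\psi$ on $M_n(\R)$,
\[
\int_{\ngot_a}\rho_1(z)\psi(Y+U)\,dU=0.
\]
\item For all $\varphi\in\Sch^\circ$, we have $\Orb_s(\rho_1(z)\varphi)=z(s)\Orb_s\varphi$.
\end{enumerate}
\end{Lem}
\begin{proof}
Put $\ell(\psi)=\int_{\ngot_a}\psi(Y+U)dU$. The group $\exp\ngot_a$ acts on $Y+\ngot_a$ by translations and $\exp\R Z_a$ acts by dilations. So $\ell\circ\rho_1(X)=0$ for $X\in\ngot_a$, and $\ell\circ\rho_1(Z_a)=c_a\ell$ for a constant $c_a$ independent of $Y$.

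A central element $z$ is congruent modulo $\ngot_a\mathcal U$ to a central element $z_a$ of the enveloping algebra of $\mgot_a\cap\mathfrak{sl}_n$. The Harish-Chandra polynomial of $z_a$ is the Harish-Chandra polynomial $\hat z$ of $z$, translated by a fixed vector. There is thus a constant $c'_a$ such that $Z_a-c_a$ divides $z_a$ whenever $\lambda(Z_a)-c'_a$ divides $\hat z(\lambda)$. In that case $\ell\circ\rho_1(z)=0$. So (i) holds if $z$ is defined by the symmetric polynomial
\[
\hat z(\lambda)=\prod_{a=1}^{n-1}\ \prod_{\pi\in\mathfrak S_n}\big(\lambda(\pi Z_a)-c'_a\big).
\]

The map $\Orb_s$ kills the image of $\Sch^\circ$ under $\rho_1(X)+\rho_2(X)$ for $X\in\mathfrak{sl}_n$. As $\rho_1$ and $\rho_2$ commute, $\Orb_s(\rho_1(z)\varphi)=\Orb_s(\rho_2(z^t)\varphi)$, where $z^t$ is the image of $z$ under the antipode. The operator $\rho_2(z^t)$ is a $\GL_n$-invariant differential operator on $\R^n$ with polynomial coefficients. It is therefore a polynomial $T(\mathcal E)$ in the Euler operator $\mathcal E$. By lemma \ref{LemOrb} (ii), assertion (ii) holds with $z(s)=T(-ns)$.

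To compute $T(-ns)$, apply $\rho_2(z^t)$ to the function $v_n^{-ns}$. This is a highest weight vector of weight $ns\varepsilon_n$, where $\varepsilon_n$ is the last diagonal entry. So $z(s)=\hat z(-\varrho-ns\varepsilon_n)$, where $\varrho$ is the half-sum of the positive roots. No diagonal entry of $Z_a$ is zero, so each factor of this product has degree $1$ in $s$.
\end{proof}

\subsubsection{Rapid decay}
Let $\mathfrak D$ be the Siegel set of the products $otu$, where $o\in\mathrm{SO}(n)$, $t=\diag(t_i)$ is positive with determinant $1$ and $t_i\leq2t_{i+1}$, and $u$ is upper unipotent with entries bounded by $1$. It has finite volume and $\mathfrak D\SL_n(\Z)=\SL_n(\R)$. Put $\|h\|=|h|+|h^{-1}|$.

\begin{Lem}\label{LemDecay}
Let $\mathbf a:M_n(\Z)\to\C$ be periodic modulo $M$ and let $b>0$. There is a seminorm $\mathbf p$ such that, for all $h\in\mathfrak D$ and all Schwartz functions $\psi$ on $M_n(\R)$,
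\[
\sum_{f\in\Pol(\Z)}\Big|\sum_{A\in M_n(\Z),\ f_A=f}\mathbf a(A)\,\rho_1(z)\psi(hAh^{-1})\Big|\leq\|h\|^{-b}\,\mathbf p(\psi).
\]
\end{Lem}
\begin{proof}
We have $h=(o\,tut^{-1})t$, and the first factor stays in a compact set. Since $z$ is central, we may assume that $h=t$. Choose $a$ so that $T=t_{a+1}/t_a$ is maximal. Below, $C$ denotes constants depending only on $n$. We have $\|t\|\ll T^C$, and $t_j/t_i\gg T$ for $i\leq a<j$. Also
\[
\sum_{A\in M_n(\Z)}(1+|tAt^{-1}|)^{-n^2-1}\ll T^C.
\]

If $A\notin\mgot_a\oplus\ngot_a$, then $|tAt^{-1}|\gg T$. The absolute values of these terms thus add up to at most $T^{C-b'}\mathbf p(\psi)$, where $b'$ is as large as we please.

The other matrices are of the form $A=Y+U$, with $Y\in\mgot_a$ and $U\in\ngot_a$ integral, and $f_A=f_Y$ does not depend on $U$. Fix $Y$ and apply Poisson summation in $U$ on each residue class modulo $M$. The term of frequency zero vanishes by lemma \ref{LemCentral} (i). The other terms are values of the partial Fourier transform of $\rho_1(z)\psi|_{\mgot_a\oplus\ngot_a}$, which is a Schwartz function on $\mgot_a\times\ngot_a^*$. They are multiplied by an inverse covolume $\ll T^C$, and their frequencies lie in a lattice all of whose non-zero vectors have length $\gg T$. Summing their absolute values over $Y$ and over the frequencies again gives at most $T^{C-b'}\mathbf p(\psi)$.
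\end{proof}

\subsubsection{The distribution $J$}
\begin{Prop}\label{PropJ}
Let $\chi$ be a Dirichlet character modulo $N$, let $M$ be a multiple of $N$ and let $s_0\neq1$ be a complex number. To each function $w:\Pol(\Z/M\Z)\to\C$ one can attach a continuous linear form $J_w$ on $\Sch$ with the following properties.
\begin{enumerate}[(i)]
\item For $\varphi\in\Sch^\circ$,
\[
J_w(\varphi)=\sum_{f\in\Pol(\Z)}w(f)L(f,\chi,s_0)\Orb_{s_0}\varphi(f),
\]
and the sum of the absolute values of the terms is at most $\mathbf p(\varphi)$.
\item Put $w^d(f)=w(f_d)$. For $\gamma\in\Gamma_0(4M^2)$ and $\varphi\in\Sch$,
\[
J_w(\omega(\tilde\gamma)\varphi)=\nu(\gamma)^n\chi(d)^rJ_{w^d}(\varphi).
\]
\item Suppose that $M=1$ and $w=1$, and put $\varphi^+(A,v)=\varphi(A+\frac12,v)$. For $\varphi\in\Sch$,
\[
J_1(\omega(\sigma)\varphi)=e(-n/8)J_1(\varphi),\qquad J_1(\omega(b_{1/2+i}\,\sigma)\varphi)=e(-n/8)J_1(\varphi^+).
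\]
\end{enumerate}
\end{Prop}
\begin{proof}
For $\mu\in(\Z/M\Z)^n$, a Schwartz function $\phi$ on $\R^n$ and $\Re s>1$, put
\[
E_{\mu,s}(\phi)=s(s-1)\int_0^\infty\sum_{v\equiv\mu,\ v\neq0}\phi(tv)\,t^{ns}\frac{dt}t.
\]
Split the integral at $t=1$ and apply Poisson summation. As in Riemann's argument, this shows that $E_{\mu,s}$ is an entire family of tempered distributions, bounded by a single seminorm when $s$ stays in a compact set.

For $\varphi\in\Sch$ and $h\in\SL_n(\R)$, define a Schwartz function on $M_n(\R)$ by
\[
\varphi_{\mu,h,s}(A)=E_{\mu,s}\big(v\mapsto\varphi(A,hv)\big).
\]
For $s$ in a compact set, each seminorm of $\varphi_{\mu,h,s}$ is at most $\|h\|^C\mathbf p(\varphi)$, with an exponent $C$ that does not depend on the seminorm.

The function $\mathbf c(A,v)=w(f_A)\chi(D(A,v))$ on integral pairs is periodic modulo $M$ and invariant under $\SL_n(\Z)$. Put
\[
k_f(h,\varphi,s)=\sum_\mu\ \sum_{A\in M_n(\Z),\ f_A=f}\mathbf c(A,\mu)\,\rho_1(z)\varphi_{\mu,h,s}(hAh^{-1}).
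\]
This is entire in $s$. For $\Re s>1$ it equals
\begin{equation}\label{EqKernel}
s(s-1)\int_0^\infty\sum_{f_A=f,\ v\neq0}\mathbf c(A,v)\,\rho_1(z)\varphi(hAh^{-1},thv)\,t^{ns}\frac{dt}t.
\end{equation}
So it is right invariant under $\SL_n(\Z)$ for these $s$, and hence for all $s$. Lemma \ref{LemDecay} with $b=C$ gives $\sum_f|k_f(h,\varphi,s)|\leq\mathbf p(\varphi)$ for $h\in\mathfrak D$. The functions
\[
I_f(\varphi,s)=\int_{\SL_n(\R)/\SL_n(\Z)}k_f(h,\varphi,s)\,dh
\]
are therefore entire, and $\sum_f|I_f(\varphi,s)|\leq\mathbf p(\varphi)$ for $s$ in a compact set.

Let $J_{w,f}(\varphi)$ be the constant term of the Laurent expansion at $s_0$ of
\[
\frac{I_f(\varphi,s)}{s(s-1)z(s)}.
\]
Cauchy's formula on a small circle around $s_0$ gives $\sum_f|J_{w,f}(\varphi)|\leq\mathbf p(\varphi)$. We define $J_w=\sum_fJ_{w,f}$.

Suppose that $\varphi\in\Sch^\circ$. Then $\rho_1(z)\varphi\in\Sch^\circ$, so only the pairs with $D(A,v)>0$ contribute to \eqref{EqKernel}. For $\Re s>n$, unfold the integral $I_f$. The orbit of $(A,v)=K(A,v)x_f$ contributes
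\[
s(s-1)\,\mathbf c(A,v)\,D(A,v)^{-s}\,\Orb_s(\rho_1(z)\varphi)(f),
\]
and the same computation with absolute values justifies the unfolding. By lemmas \ref{LemOrbits} and \ref{LemCentral} (ii),
\[
\frac{I_f(\varphi,s)}{s(s-1)z(s)}=w(f)L(f,\chi,s)\Orb_s\varphi(f).
\]
This identity persists by analytic continuation, and its right-hand side is holomorphic at $s_0$ by corollary \ref{CorZero}. This proves (i).

For fixed $\mu$, $h$ and $s$, the map $\varphi\mapsto\rho_1(h^{-1})\rho_1(z)\varphi_{\mu,h,s}$ commutes with $\omega$. Moreover $D(dA,v)=d^rD(A,v)$. So \eqref{EqTheta} shows that $\sum_fk_f(h,\varphi,s)$ satisfies the identity (ii), and then so does $J_w$.

If $M=1$ and $w=1$, then $\mathbf c=1$. The first identity of (iii) follows in the same way from Poisson summation on $M_n(\Z)$, which is self-dual for $\tr AA'$. For the second, note that $\omega(b_{1/2+i})$ is multiplication by $e(Q(A)/2)$. The functions $e(Q(A)/2)$ and $e(\tr A/2)$ are invariant under conjugation and agree on $M_n(\Z)$. Multiplying a test function by one or the other thus has the same effect on $k_f$. Finally $e(\tr A/2)\,\omega(\sigma)\varphi=\omega(\sigma)\varphi^+$ by \eqref{EqWeil}.
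\end{proof}

\begin{Cor}\label{CorGrowth}
For fixed $n$, $\chi$ and $s_0\neq1$, the numbers $L(f,\chi,s_0)$ are bounded by a polynomial in $|f|$.
\end{Cor}
\begin{proof}
Apply proposition \ref{PropJ} (i) with $w=1$ to $\varphi_u$, where $u$ is the translate of a fixed bump function centered at $f$.
\end{proof}

\section{Main results and their proofs}\label{SecMain}
\subsection{The main theorem}
\subsubsection{Statement}
\begin{Theo}\label{TheoMain}
Let $n\geq2$ and $k\geq1$. Fix the following data.
\begin{enumerate}
\item A Dirichlet character $\chi$ modulo $N\geq1$ such that $\chi(-1)=(-1)^k$.
\item A multiple $M$ of $N$ and a function $w:\Pol(\Z/M\Z)\to\C$.
\item A symmetric polynomial $P$, homogeneous of degree $m$, such that $\Delta_kP=0$.
\end{enumerate}
Then
\[
H_w(\tau)=\sum_{f\in\Pre(\Z)}w(f)P(f)L(f,\chi,1-k)\,q^{Q(f)}
\]
is a holomorphic modular form of weight $\kappa=n/2+kr+m$. More precisely, for all $\gamma\in\Gamma_0(4M^2)$,
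\begin{equation}\label{EqModular}
H_w(\gamma\tau)=\chi(d)^r\,j(\gamma,\tau)^n(c\tau+d)^{kr+m}H_{w^d}(\tau).
\end{equation}
If moreover $M=1$ and $w=1$, then $H_1$ vanishes at the cusp $1/2$ and
\begin{equation}\label{EqFricke}
H_1(-1/4\tau)=i^{kr+m}(2\tau/i)^\kappa H_1(\tau).
\end{equation}
\end{Theo}

We first draw three corollaries. The first two contain theorem \ref{TheoIntro}.

Put $\Psi=\sum_{l\text{ odd}}\sigma_1(l)q^l$. Recall from \cite{Cohen} that the ring of modular forms on $\Gamma_0(4)$ is $\C[\theta,\Psi]$. The Fricke involution $H\mapsto(2\tau/i)^{-\kappa}H(-1/4\tau)$ fixes $\theta$ and changes the sign of $\theta^4-32\Psi$.

\begin{Cor}\label{CorMean}
Let $k\geq2$ be even and put $\kappa=n/2+kr$. The series $H_{n,k}$ is a modular form of weight $\kappa$ on $\Gamma_0(4)$. It differs by a cusp form from
\[
c_{n,k}\,\theta^{2\kappa}\quad\text{if }4\mid kr,\qquad\qquad c_{n,k}\,\theta^{2\kappa-4}(\theta^4-32\Psi)\quad\text{otherwise.}
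\]
In particular, the coefficients of $q^l$ in $H_{n,k}$ and in this form differ by $O(l^{\kappa/2})$.
\end{Cor}
\begin{proof}
Take $M=1$ and $P=1$ in theorem \ref{TheoMain}, and note that $j^4=(c\tau+d)^2$. The constant term is $\zeta(x^n,1-k)$, which equals $c_{n,k}$ by proposition \ref{PropEuler}. The two forms thus agree at $\infty$. They agree at $0$ by \eqref{EqFricke}, and both vanish at $1/2$. The last assertion is Hecke's bound.
\end{proof}

\begin{Cor}\label{CorPoisson}
Let $k\geq2$ be even. The formula
\[
\Lambda(u)=\sum_{f\in\Pre(\Z)}\zeta(f,1-k)\,u(\alpha_1,\dots,\alpha_n)
\]
defines a continuous linear form on the symmetric Schwartz functions on $\R^n$, and $\Lambda\circ\mathcal F_k=i^{kr}\Lambda$.
\end{Cor}
\begin{proof}
Continuity follows from corollary \ref{CorGrowth}. Let $P$ be as in theorem \ref{TheoMain} and put $u_t=Pe^{-\pi tQ}$, so that $\Lambda(u_t)=H_1(it/2)$. By \eqref{EqBochner} and \eqref{EqFricke},
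\[
\Lambda(\mathcal F_ku_t)=(-i)^mt^{-\kappa}H_1(i/2t)=i^{kr}\Lambda(u_t).
\]
Differentiating at $t=1$ gives the identity for the functions $Q^jPe^{-\pi Q}$. These span a dense subspace (appendix \ref{AppDunkl}).
\end{proof}

\begin{Cor}\label{CorTrace}
Let $k$ and $\chi$ be as in theorem \ref{TheoMain} and let $t\in\Z$. The series
\[
h_t(\tau)=\sum_{f\in\Pre(\Z),\ \alpha_1+\dots+\alpha_n=t}L(f,\chi,1-k)\,q^{Q(f)-t^2/n}
\]
is a holomorphic modular form of weight $(n-1)/2+kr$ on a congruence subgroup.
\end{Cor}
\begin{proof}
Take $P=1$ and $M=nN$, and let $w$ be the characteristic function of the polynomials of trace congruent to $t$ modulo $n$. The substitution $f(x)\mapsto f(x-1)$ adds $n$ to the trace. It changes neither the isomorphism class of $R_f$ nor $Q(f)-(\sum\alpha_i)^2/n$. So
\[
H_w=h_t\cdot\sum_{l\equiv t\bmod n}q^{l^2/n}.
\]
The last factor is a non-zero modular form of weight $1/2$, which gives the transformation law of $h_t$. Holomorphy on the upper half-plane and at the cusps follows from corollary \ref{CorGrowth}.
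\end{proof}

For $n=2$ and $N=1$, the series $h_0(2\tau)+h_1(2\tau)$ is $\zeta(1-k)$ times Cohen's series.

\subsubsection{Examples}\label{SubExamples}
We take $k=2$ and put $\Phi=\Psi(\theta^4-16\Psi)$, a form fixed by the Fricke involution. We use proposition \ref{PropEuler} and the values $\zeta_{\Q(\sqrt5)}(-1)=1/30$ and $\zeta_{\Q(\sqrt2)}(-1)=1/12$. If the only singularity of $\operatorname{Spec}R_f$ above $p$ is an $\mathbb F_p$-point where two regular branches cross transversally, then the local ring there has $1+(j-1)p$ ideals of length $j\geq1$. In that case $E_p(t)=1-t+pt^2$, which gives $E_2(2)=7$ and $E_3(3)=25$.

\paragraph{Degree 3:}
Here $c_{3,2}=1/362880$. The forms of weight $15/2$ and Fricke sign $-1$ make up a space of dimension $2$. So $H_{3,2}$ is determined by the polynomials $x^3$ and $x^2(x\pm1)$, and
\begin{align*}
c_{3,2}^{-1}H_{3,2}&=\theta^3(\theta^4-32\Psi)(\theta^8+44\Phi)\\
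&=1+42q-1428q^2-712q^3-20370q^4-116040q^5+\cdots
\end{align*}
Up to the substitutions $x\mapsto\pm x+l$, the polynomials with $Q(f)\leq5$ are the following.
\[
\begin{array}{l|r||l|r}
f&\zeta(f,-1)/c_{3,2}&f&\zeta(f,-1)/c_{3,2}\\\hline
x^3&1&x(x^2-2)&-17640\\
x^2(x-1)&21&(x-1)(x^2+x-1)&-1008\\
x^3-x&-1470&x(x+1)(x-2)&-36750\\
x(x^2-x-1)&-1008&(x-1)(x^2-2)&-2520\\
x^2(x-2)&U&x^3-x^2-2x+1&V
\end{array}
\]
The coefficients of $q^2,\dots,q^5$ give the four relations
\begin{align*}
-1428&=2\cdot21-1470,\\
-712&=2(1-1008+U),\\
-20370&=-17640+2(-1008-1008+U),\\
-116040&=2(-1470-36750-2520+V).
\end{align*}
The first is an identity. The second and third both give $U=651=21\cdot31$. The fourth gives $V=-17280$, that is $\zeta_F(-1)=-1/21$ for the cubic field $F$ of discriminant $49$, which is the known value.

\paragraph{Degree 4:}
Here $c_{4,2}=1/87091200$ and the relevant space has dimension $4$. By the inequality of arithmetic and geometric means, a quartic $f\in\Pre(\Z)$ with $Q(f)<4$ is divisible by $x$. The Euler factors found above then give
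\begin{align*}
c_{4,2}^{-1}H_{4,2}&=1-40q-2856q^2-30112q^3+\cdots\\
&=\theta^{28}-96\,\theta^{20}\Phi-1296\,\theta^{12}\Phi^2-1024\,\theta^4\Phi^3.
\end{align*}
Every totally real quartic field occurs in the sum on the left-hand side.

\subsection{Proof of the main theorem}
We put $s_0=1-k$, write $\Orb$ for $\Orb_{s_0}$ and let $J_w$ be as in proposition \ref{PropJ}.

\subsubsection{The test function}
Put $\mathcal H_k=2\pi Q-\Delta_k/8\pi$. Since $\Delta_kQ=2n+4kr$, since $\Delta_kP=0$ and since $P$ is homogeneous of degree $m$,
\[
\Delta_k(Pe^{-2\pi Q})=\big(16\pi^2Q-8\pi m-2\pi(2n+4kr)\big)Pe^{-2\pi Q}.
\]
In other words
\begin{equation}\label{EqEigen}
(\mathcal H_k-\kappa)(Pe^{-2\pi Q})=0,
\end{equation}
and this holds on the whole of $\Pol(\R)$ by analyticity.

There is a constant $C$ such that $(1+|f|^2)^{1/n}\leq C(1+Q(f))$ for all $f\in\Pre$. Let $\eta$ be a smooth function on $\R$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put
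\[
u(f)=P(f)\,e^{-2\pi Q(f)}\,\eta\big((1+|f|^2)^{1/n}-C(1+Q(f))\big).
\]
On the support of $u$, the function $Q(f)$ grows at least like $|f|^{2/n}$. So $u$ is a Schwartz function on $\Pol(\R)$. It agrees with $Pe^{-2\pi Q}$ on a neighborhood of $\Pre$.

By lemma \ref{LemOrb} (i), there exists $\varphi\in\Sch^\circ$ with $\Orb\varphi=u$. Put $\varphi'=(\mathcal H-\kappa)\varphi$, which also belongs to $\Sch^\circ$. Proposition \ref{PropRadial} gives $\Orb\varphi'=(\mathcal H_k-\kappa)u$. By \eqref{EqEigen},
\begin{equation}\label{EqVanish}
\Orb\varphi'=0\quad\text{on }\Pre.
\end{equation}

\subsubsection{From the Borel subgroup to the metaplectic group}
Consider the smooth functions
\[
F_w(g)=J_w(\omega(g)\varphi),\qquad F'_w(g)=J_w(\omega(g)\varphi')
\]
on $\Mp$. Let $\psi\in\Sch^\circ$. As $n^2/2-rs_0=n/2+kr$, equation \eqref{EqWeil} and lemma \ref{LemOrb} (ii) give
\[
\Orb(\omega(b_\tau)\psi)(f)=y^{n/4+kr/2}\,e(xQ(f))\,\Orb\psi(f_{\sqrt y}).
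\]
We insert this in proposition \ref{PropJ} (i). By corollary \ref{CorZero}, only the $f\in\Pre(\Z)$ contribute, and for them $f_{\sqrt y}$ belongs to $\Pre$. Taking $\psi=\varphi$, and then $\psi=\varphi'$ and using \eqref{EqVanish}, we obtain
\begin{equation}\label{EqOnB}
F_w(b_\tau)=y^{\kappa/2}H_w(\tau),\qquad F'_w(b_\tau)=0.
\end{equation}

Let $\tilde\Gamma$ be the inverse image of $\Gamma_1(4M^2)$ in $\Mp$. The kernel of $\Mp\to\SL_2(\R)$ acts by scalars in $\omega$. So proposition \ref{PropJ} (ii) shows that left translation by an element of $\tilde\Gamma$ multiplies $F'_w$ by a scalar. Hence $F'_w$ vanishes on $\tilde\Gamma B$. By lemma \ref{LemDense}, it vanishes identically.

Let $o_t$ be the one-parameter subgroup of $\Mp$ generated by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then
\[
\Big(\frac d{dt}-i\kappa\Big)F_w(go_t)=iF'_w(go_t)=0,
\]
so $F_w(go_t)=e^{i\kappa t}F_w(g)$. The square root attached to $o_t$ takes the value $e^{-it/2}$ at $i$, and every element of $\Mp$ is of the form $b_\tau o_t$. Together with \eqref{EqOnB}, this gives
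\begin{equation}\label{EqLift}
F_w((\gamma,\xi))=\xi(i)^{-2\kappa}H_w(\gamma i)\qquad\text{for all }(\gamma,\xi)\in\Mp.
\end{equation}

The function $\varphi$ does not depend on $w$. Evaluating \eqref{EqLift} at $\tilde\gamma b_\tau$ and applying proposition \ref{PropJ} (ii) therefore gives \eqref{EqModular}. The coefficients of $H_w$ grow polynomially by corollary \ref{CorGrowth}, so $H_w$ is holomorphic on the upper half-plane and at all the cusps.

Suppose now that $M=1$ and $w=1$. Evaluating \eqref{EqLift} at $\sigma b_\tau$ and applying the first identity of proposition \ref{PropJ} (iii) gives
\[
H_1(-1/4\tau)=e(-n/8)(2\tau)^\kappa H_1(\tau),
\]
which is \eqref{EqFricke}. In the same way, the second identity and lemma \ref{LemOrb} (ii) give
\[
H_1\Big(\frac12-\frac1{4\tau}\Big)=e(-n/8)(2\tau)^\kappa\sum_{f\in\Pre(\Z)}P(f^+)\,\zeta(f,1-k)\,q^{Q(f^+)}.
\]
As $-1/2$ is not an algebraic integer, all the exponents $Q(f^+)$ are positive. So $H_1$ vanishes at the cusp $1/2$. This completes the proof of theorem \ref{TheoMain}.\qed

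\paragraph{Concluding remarks:}
(i) Suppose that $w$ is supported on the polynomials which are irreducible modulo some prime dividing $M$. Then only orders in totally real fields $F$ of degree exactly $n$ occur in $H_w$. By proposition \ref{PropEuler}, each $L(f,\chi,1-k)$ is then the product of $L(F,\chi,1-k)$ and an element of $\Z[\chi]$.

(ii) Proposition \ref{PropJ} holds at every $s_0\neq1$. The points $1-k$ are distinguished only by corollary \ref{CorZero}, which confines the sum to the region where $Q$ is positive.

(iii) We have not determined the cuspidal part of $H_{n,k}$, and we have treated only the base field $\Q$. It is natural to look for the Petersson products of $H_{n,k}$ with Hecke eigenforms, and for a Hilbert modular version of theorem \ref{TheoMain} extending \cite{Su}.

\appendix
\section{Appendix}
\subsection{The Dunkl transform}\label{AppDunkl}
Let $k\geq0$ and let $E_k(x,y)$ be the Dunkl kernel of the symmetric group acting on $\R^n$, with multiplicity $k$. We normalize the Dunkl transform by
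\[
\mathcal F_ku(y)=\frac{\int u(x)E_k(x,-2\pi iy)\prod_{i<j}|x_i-x_j|^{2k}dx}{\int e^{-\pi|x|^2}\prod_{i<j}|x_i-x_j|^{2k}dx},
\]
so that $\mathcal F_0$ is the usual Fourier transform. The restriction of the Dunkl Laplacian to symmetric functions is $\Delta_k$. Corollary \ref{CorPoisson} uses the following three facts, which play no role elsewhere.
\begin{enumerate}
\item The operator $\mathcal F_k$ is a continuous automorphism of the Schwartz space of $\R^n$ commuting with permutations (\cite{deJeu}).
\item If $P$ is symmetric, homogeneous of degree $m$ and killed by $\Delta_k$, then for $t>0$ (\cite{Dunkl})
\begin{equation}\label{EqBochner}
\mathcal F_k(Pe^{-\pi tQ})=(-i)^m\,t^{-n/2-kr-m}\,Pe^{-\pi Q/t}.
\end{equation}
\item Every symmetric polynomial is a linear combination of products $Q^jP$ with $P$ as above (\cite{DunklXu}).
\end{enumerate}
As Hermite functions span a dense subspace of the Schwartz space, the third fact shows that the functions $Q^jPe^{-\pi Q}$ span a dense subspace of the symmetric Schwartz functions.

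\end{document}
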